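\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\newtheorem*{remark*}{Remark}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\Crit}{\operatorname{Crit}}

\title[Small hypersurfaces in families of endomorphisms]{Small hypersurfaces in families of endomorphisms: Bogomolov property and the domain of the height inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

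\begin{document}

\begin{abstract}
Consider a family of polarized endomorphisms $f_t$ and of hypersurfaces $Y_t$, defined over a number field. We prove that if the canonical height of $Y_t$ tends to zero along a generic sequence of parameters, then it vanishes on a Zariski dense set. We also determine the largest Zariski open set on which this height dominates an ample height of the parameter: its complement is the Zariski closure of the parameters of height zero and of the stable algebraic curves. In particular, the bifurcation measure vanishes if and only if stable curves are Zariski dense. For the critical height on the moduli space of degree $d$ endomorphisms of $\Pb^k$, the open set is non-empty for all $k,d\geq2$.

The proofs combine the density of preperiodic points given by bifurcation currents with a comparison between nef heights which need not be big.
\end{abstract}

\maketitle
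\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $S$ be an irreducible quasi-projective variety over $\Qb$, and let $\pi:\cX\to S$ be a smooth projective morphism with connected fibers of dimension $k\geq1$. Let $f:\cX\to\cX$ be an endomorphism over $S$ with $f^*\mathcal{L}\simeq\mathcal{L}^{\otimes d}$, where $\mathcal{L}$ is relatively ample and $d\geq2$. Finally, let $\cY\subset\cX$ be a non-zero effective divisor, flat over $S$. We call $(f,\cY)$ a \emph{family of marked hypersurfaces}. The main example is the critical divisor of a family of endomorphisms of $\Pb^k$. This article is about the function
\[t\in S(\Qb)\longmapsto\hh_{f_t}(Y_t)\in\mathbb{R}_+,\]
where $\hh_{f_t}$ is the canonical height. It vanishes whenever preperiodic points are Zariski dense in $Y_t$, for instance when $Y_t$ is preperiodic.

There are two visible reasons why this function may fail to dominate the height of $t$:
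\begin{itemize}
\item it may vanish at some parameters;
\item $S$ may contain a \emph{stable curve}, that is, an irreducible algebraic curve over whose function field $\cY$ has canonical height zero.
\end{itemize}
We show that these are the only ones.

The second condition has a complex analytic meaning. Let $\hT_f$ be the fibered Green current. The \emph{bifurcation current} of the family is
\[T_{f,\cY}:=\pi_*\big(\hT_f^{\,k}\wedge[\cY]\big),\]
and its \emph{bifurcation measure} $\mu_{f,\cY}$ is a positive multiple of $T_{f,\cY}^{\dim S}$. By Gauthier and Vigny \cite{GV}, a curve is stable exactly when the bifurcation current vanishes on it. For the critical divisor, this is stability in the sense of Berteloot, Bianchi and Dupont \cite{BBD}.

When $\mu_{f,\cY}\neq0$, Yuan and Zhang \cite{YZ} and Gauthier, Taflin and Vigny \cite{GTV} proved that $\hh_{f_t}(Y_t)\geq\varepsilon h(t)-C$ on a Zariski open set. Their results extend the height inequality of Dimitrov, Gao and Habegger \cite{DGH} for abelian schemes. Two questions remain: when does the measure vanish, and when can the constant $C$ be removed? For abelian schemes, the first is answered by Gao \cite{Gao} through functional transcendence. The second is a problem of Bogomolov type.

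\medskip

Our first result deals with the second question. It makes no assumption on the bifurcation measure.

\begin{Theorem}[From small height to height zero]\label{tm:A}
Let $(f,\cY)$ be a family of marked hypersurfaces over $S$. Assume that, for every $\varepsilon>0$, the parameters $t\in S(\Qb)$ with $\hh_{f_t}(Y_t)<\varepsilon$ are Zariski dense. Then the parameters with $\hh_{f_t}(Y_t)=0$ are Zariski dense.
\end{Theorem}

For $k=1$, height zero means preperiodic. Thus a subvariety of the moduli space of rational maps which carries a generic sequence of small critical height contains a Zariski dense set of postcritically finite maps. For curves in that space, this follows from the work of Ji and Xie \cite{JX} on the dynamical Andr\'e--Oort conjecture. Such implications are usually obtained by classifying the families with small points. The proof given here involves no classification, which is why it works in every dimension.

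Fix a Weil height $h\geq0$ attached to an ample line bundle on a projective compactification of $S$.

\begin{Theorem}[The domain of the height inequality]\label{tm:B}
Let $(f,\cY)$ be a family of marked hypersurfaces over $S$.
\begin{enumerate}
\item The measure $\mu_{f,\cY}$ vanishes if and only if the union of the stable curves is Zariski dense in $S$.
\item Let $\mathscr{E}\subset S$ be the Zariski closure of the union of the stable curves and of the parameters with $\hh_{f_t}(Y_t)=0$. There is $\varepsilon>0$ such that
\[\hh_{f_t}(Y_t)\geq\varepsilon\,(h(t)+1)\quad\text{for all } t\in(S\setminus\mathscr{E})(\Qb).\]
Every closed set outside which such an inequality holds contains $\mathscr{E}$.
\end{enumerate}
\end{Theorem}

So the vanishing of the bifurcation measure, which is an analytic condition, is always witnessed by algebraic subfamilies. For products of maps of $\Pb^1$, where the dynamical relations can be classified, non-degeneracy and uniformity have recently been studied by DeMarco and Mavraki \cite{DM3} and by Ji and Yap \cite{JY}. In higher dimension, bifurcation measures have been shown to be non-zero by means of isolated Latt\`es maps and of blenders \cite{GTV,GT}.

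Let us now turn to the critical height $h_{\mathrm{crit}}(f):=\hh_f(\Crit(f))$ on the moduli space $\mathscr{M}_d^k$ of degree $d$ endomorphisms of $\Pb^k$. It is asked in \cite{GTV} which subvarieties have zero bifurcation measure. By Theorem~\ref{tm:B}, they are exactly those in which stable algebraic curves are Zariski dense. The next result adds that the set $\mathscr{E}$ is not the whole moduli space.

\begin{Theorem}[The critical height is big]\label{tm:C}
Fix $k,d\geq2$ and an ample height $h\geq0$ on $\mathscr{M}_d^k$. Let $\mathscr{E}_d^k$ be the Zariski closure of the union of the stable curves and of the classes of critical height zero. Then $\mathscr{E}_d^k\neq\mathscr{M}_d^k$, and there is $\varepsilon>0$ with
\[h_{\mathrm{crit}}\geq\varepsilon\,(h+1)\quad\text{on }(\mathscr{M}_d^k\setminus\mathscr{E}_d^k)(\Qb).\]
Moreover, one can choose $\varepsilon$, an integer $B$ and a dense Zariski open set $U\subset\mathscr{M}_d^k$ such that, for $[f]\in U(\Qb)$, the set
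\[\big\{x\in\Crit(f)(\Qb)\;:\;\hh_f(x)\leq\varepsilon\,(h([f])+1)\big\}\]
lies in a closed subset of $\Pb^k$ of codimension at least $2$ and degree at most $B$.
\end{Theorem}

This settles the bigness of the critical height on $\mathscr{M}_d^k$, see \cite[Problem~6.3.9]{YZ}. It strengthens the sparsity of postcritically finite maps \cite[Theorem~B]{GTV}. It also carries the uniform bound of \cite[Theorem~D]{GTV} from polynomial maps of the plane to endomorphisms of $\Pb^k$. The uniformity arguments of \cite{GTV,GT} use non-negative local Green functions, which exist only for polynomial maps. We use instead a trapping region, together with the open set of bifurcations constructed in \cite{GTV}.

\medskip

The arithmetic ingredient of Theorems~\ref{tm:A} and~\ref{tm:B} is the following statement. Here $\nu$ denotes the geometric numerical dimension and $\ess$ the essential minimum, see Section~\ref{sec:adelic}.

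\begin{Theorem}[Comparison of nef heights]\label{tm:D}
Let $L$ and $M$ be nef adelic line bundles on a quasi-projective variety $V$ over $\Qb$, with $\nu(L+M)=\nu(L)$. There are a constant $C>0$ and a dense Zariski open set on which $h_M\leq C(h_L+1)$. If moreover $\ess(L+M)=0$, they can be chosen so that $h_M\leq Ch_L$.
\end{Theorem}

The usual method, based on Siu's inequality, gives such estimates only up to an error $\delta(h+1)$, on an open set depending on $\delta$. This cannot show that a height is exactly zero. To remove the error, we prove that a point which violates the inequality lies on a proper subvariety that is as degenerate as $V$, and we apply Siu's inequality again on that subvariety. This step borrows from Demailly's self-intersection inequality for Lelong numbers \cite{De} and from the differentiation argument in Faltings' product theorem \cite{Fa}.

We apply Theorem~\ref{tm:D} on a fiber power of $\cY$, with as many factors as the rank of the bifurcation current. There the Green current has maximal rank. Preperiodic points are then Zariski dense, by a theorem of DeMarco and Mavraki \cite{DM2} which extends an argument of Dujardin \cite{Du}. The use of fiber powers goes back to \cite{DGH}, and to \cite{GTV,DM1} in dynamics.

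\begin{remark*}\normalfont
These results stop short of a classification. We do not prove that a hypersurface of height zero has dense preperiodic points, nor that critical height zero implies postcritically finite when $k\geq2$. We do not classify the stable curves either. Codimension one is essential to the method. In arbitrary codimension, Theorem~\ref{tm:A} would reduce the relative Bogomolov conjecture \cite{DGH2} to the relative Manin--Mumford theorem \cite{GH}.
\end{remark*}

\subsection*{Organization of the article}
Section~\ref{sec:adelic} collects the facts we use on adelic line bundles. In Section~\ref{sec:negative}, we construct degenerate subvarieties through points of negative height. Theorem~\ref{tm:D} is proved in Section~\ref{sec:comparison}. Section~\ref{sec:fiber} contains the dynamical part of the argument. Theorems~\ref{tm:A}, \ref{tm:B} and~\ref{tm:C} are proved in Section~\ref{sec:proofs}.

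\section{Nef adelic line bundles and their numerical dimension}\label{sec:adelic}

\subsection{Conventions}
Varieties are irreducible and defined over $\Qb$. We work over a number field which is enlarged when necessary, and we normalize heights and intersection numbers so that they do not depend on it. Line bundles have rational coefficients and are written additively.

We use adelic line bundles on quasi-projective varieties as in \cite{YZ}. They are limits, for the boundary topology, of \emph{model} line bundles, i.e.\ of hermitian line bundles on projective integral models. Throughout the article, \emph{nef} means a limit of nef models, which is called strongly nef in \cite{YZ}. Nef line bundles have non-negative heights. A section is \emph{effective} if its norm is at most $1$ everywhere, at every place. We write $\one$ for the trivial bundle with constant archimedean metrics and $h_{\one}=1$.

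If $Z\subset V$ is a closed subvariety of dimension $z$, the arithmetic intersection number is denoted by $(N_0\cdots N_z|Z)$. We omit $Z$ when $Z=V$. The geometric intersection number is then $(\one\cdot N_1\cdots N_z|Z)$, and any product containing $\one$ twice is zero. Put $n=\dim V$. A nef line bundle $N$ is \emph{big} if $N^{n+1}>0$, and \emph{geometrically big} if $\one\cdot N^n>0$. In the second case $N+\one$ is big. The essential minimum is
\[\ess(N):=\sup_U\ \inf_{x\in U(\Qb)}h_N(x),\]
where $U$ runs over the dense Zariski open sets.

We use the following results, in which $A$, $B$, $A_i$ and $N_i$ are nef.

\begin{itemize}
\item[(P1)] Intersection numbers of nef line bundles are non-negative. If a multiple of $A-B$ has an effective section which does not vanish identically on $Z$, then $(B\cdot N_1\cdots N_z|Z)\leq(A\cdot N_1\cdots N_z|Z)$. See \cite[\S4.1]{YZ}.
\item[(P2)] (Arithmetic Siu inequality, \cite{Yu}, \cite[Theorem~5.2.2]{YZ}.) If $A^{n+1}>(n+1)A^n\cdot B$, then a multiple of $A-B$ has a non-zero effective section. In particular, if $A$ is big, this holds for $CA-B$ with $C$ large, and $h_B\leq Ch_A$ on a dense open set.
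\item[(P3)] (Projection formula, \cite[Proposition~1.3]{Mo}.) Let $\rho:W\to Z$ be a surjective morphism of projective varieties, with generic fiber $W_\eta$ of dimension $i$. For model line bundles,
\[(A_1\cdots A_i\cdot\rho^*N_0\cdots\rho^*N_z|W)=\deg(A_1\cdots A_i\cdot W_\eta)\,(N_0\cdots N_z|Z).\]
\item[(P4)] (Hodge index inequality.) If $\mathbf{N}=N_1\cdots N_{n-1}$, then $(A\cdot B\cdot\mathbf{N})^2\geq(A^2\cdot\mathbf{N})(B^2\cdot\mathbf{N})$. For models this is \cite[Theorem~2.9]{Ik}, and it passes to the limit.
\item[(P5)] The number $\one\cdot N_1\cdots N_n$ is the integral over $V(\C)$ of the wedge product of the curvature currents \cite[Lemma~5.4.4]{YZ}.
\item[(P6)] (Zhang's inequalities, \cite{Zh}, \cite[Theorem~5.3.3]{YZ}.) If $A$ is geometrically big, then
\[\ess(A)\geq\frac{A^{n+1}}{(n+1)\,\one\cdot A^n}\geq\frac{\ess(A)}{n+1}.\]
\end{itemize}

For a regular function $x$ on $V$, let $H_x$ be the pull-back by $x$ of $\mathcal{O}_{\Pb^1}(1)$ with the Weil metric. It is nef. The Weil metric has self-intersection zero. By (P3) and a passage to the limit, any intersection number containing $H_x$ twice therefore vanishes, on any subvariety.

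\subsection{The numerical dimension}
Let $\alpha$ be nef, and let $H$ be nef and geometrically big. We set
\[\nu(\alpha):=\max\{j\;:\;\one\cdot\alpha^j\cdot H^{n-j}>0\}.\]
By (P1) and (P2), applied to the big line bundle $H+\one$, this does not depend on $H$. Clearly $\nu(\alpha+\one)=\nu(\alpha)$.

\begin{lemma}\label{lm:vanishing}
Let $r=\nu(\alpha)$. Every product of $n+1$ nef line bundles in which $\alpha$ occurs at least $r+2$ times is zero.
\end{lemma}

\begin{proof}
We may assume $r<n$. Expanding powers of sums, we see that it is enough to prove $\alpha^{r+2}\cdot H^{n-r-1}=0$ for every nef and geometrically big $H$. Put $\mathbf{N}=\alpha^r\cdot H^{n-r-1}$. Then $\one\cdot\alpha\cdot\mathbf{N}=0$ and $\one\cdot H\cdot\mathbf{N}>0$. Applied to $\alpha$ and $H+c\one$, (P4) gives
\[(\alpha\cdot H\cdot\mathbf{N})^2\geq2c\,(\alpha^2\cdot\mathbf{N})(\one\cdot H\cdot\mathbf{N}).\]
Letting $c\to\infty$, we get $\alpha^2\cdot\mathbf{N}=0$.
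\end{proof}

\section{Degenerate subvarieties through points of negative height}\label{sec:negative}

\subsection{Statement}
We say that an adelic line bundle $P$ is \emph{pseudo-effective} if there is a nef $H$ such that, for every rational $\delta>0$, a multiple of $P+\delta H$ has a non-zero effective section. On a point, this means $h_P\geq0$.

\begin{definition}
Let $\alpha$ be nef on $V$. A closed subvariety $Z\subset V$, of dimension $z$ and codimension $p$, is \emph{dominated by} $\alpha$ if there is $C>0$ such that
\[(N_0\cdots N_z|Z)\leq C\,\alpha^p\cdot N_0\cdots N_z\]
for all nef $N_0,\ldots,N_z$ on $V$.
\end{definition}

The variety $V$ itself is dominated by $\alpha$. If $Z$ is dominated by $\alpha$ and $Z'\subset Z$ is dominated by $\alpha|_Z$, then $Z'$ is dominated by $\alpha$.

\begin{proposition}\label{prop:domination}
Let $\alpha$ and $N$ be nef on $V$, and assume that $P=\alpha-N$ is pseudo-effective. Every point $x\in V(\Qb)$ with $h_P(x)<0$ lies on a closed subvariety $Z\neq V$ which is dominated by $\alpha$.
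\end{proposition}

\subsection{Leading jets}
The only analytic input is Cauchy's inequality, in the following form.

\begin{lemma}\label{lm:jets}
Let $X$ be a smooth projective variety, $A$ a model line bundle on $X$, and $\tau>0$. There is a nef model line bundle $G$, generated by its effective sections, with the following property.

Let $s$ be a non-zero effective section of a multiple $mA$, let $W\subset X$ be a closed subvariety, and let $l$ be the multiplicity of $s$ at the generic point of $W$. Then $\big(m(A+\tau\one)+lG\big)|_W$ has a non-zero effective section which is, locally, the restriction to $W$ of an $\mathcal{O}_X$-linear combination of partial derivatives of $s$ of order $l$.
\end{lemma}

\begin{proof}
Choose a very ample $G_0$ such that $T_X\otimes G_0$ is generated by global sections $\xi_1,\ldots,\xi_q$. Endow $G_0$ with the Weil metric of a projective embedding.

The derivatives of $s$ of order less than $l$ vanish on $W$. Hence the terms of degree $l$ of its Taylor expansions define a non-zero section $j(s)$ of $(\mathrm{Sym}^l\Omega_X\otimes mA)|_W$. Evaluating it on $\sum y_i\xi_i$ gives a non-zero polynomial in $y_1,\ldots,y_q$, whose coefficients are sections of $(mA+lG_0)|_W$. Let $\sigma$ be a non-zero coefficient. It has the required local form.

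Put $\tau_v=\tau$ at the archimedean places and $\tau_v=0$ at the others. There are radii $r_v\in(0,1]$, equal to $1$ for almost all $v$, with the following property. Let $w\in X(\C_v)$, let $e$ be a unit vector of $G_0$ at $w$, and let $\xi=\sum y_i\xi_i(w)/e$ with $|y_i|_v\leq1$. Then there is an analytic map from the open disc of radius $r_v$ to $X$, with value $w$ and derivative $\xi$ at the origin, along which $A$ has a frame whose norm varies by a factor at most $e^{\tau_v}$. At an archimedean place this follows from compactness. At a finite place one uses finitely many affinoid charts with \'etale coordinates on which the model of $A$ is trivial. One can take $r_v=1$ as soon as the model of $X$ is smooth at $v$ and the $\xi_i$ are integral.

Cauchy's inequality on these discs, and then in the variables $y_i$, gives $\|\sigma\|_v\leq r_v^{-l}e^{m\tau_v}$. We may assume that $r_v$ belongs to the value group of the base field. It remains to take for $G$ the bundle $G_0$ with its metric at $v$ multiplied by $r_v$.
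\end{proof}

\subsection{Proof of Proposition~\ref{prop:domination}}
The hypotheses force $\dim V\geq1$. The normalization map is finite, and intersection numbers do not change on passing to dense open sets. So we may assume that $V$ is normal and affine, and that the line bundles underlying $\alpha$, $N$ and $H$ are trivial. Sections are then regular functions on $V$.

Choose an affine integral model on which these trivializations are defined, and embed it as a closed subscheme of an affine space. The hyperplane at infinity, with the Weil metric and with $\one$ added, is a nef and big boundary divisor. A multiple of it is larger than $H$, so we may assume that it is $H$. By definition of the boundary topology, for each $\delta>0$ there are a model $A_0$ and a nef model $A$ with
\begin{equation}\label{eq:models}
P+\delta H\leq A_0\leq P+3\delta H,\qquad\alpha+\delta H\leq A\leq\alpha+3\delta H.
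\end{equation}

\medskip
\noindent\emph{\textbf{Step 1: Sections with large multiplicity at $x$.}}
Let $s_j$ be a non-zero effective section of $m_j(P+H/j)$. Choose $A_0$ as in \eqref{eq:models}, with $\delta$ so small that $h_{A_0}(x)<0$. Let $\tilde x$ be a point above $x$ on a resolution of the compactification on which $A_0$ is defined. For large $j$, the function $s_j$ is an effective section of $m_jA_0$. Apply Lemma~\ref{lm:jets} with $W=\{\tilde x\}$ and $0<\tau<-h_{A_0}(x)$. This gives
\[0\leq m_j\big(h_{A_0}(x)+\tau\big)+\operatorname{ord}_{\tilde x}(s_j)\,h_G(\tilde x),\]
so $\liminf_j\operatorname{ord}_{\tilde x}(s_j)/m_j>0$.

The line bundle $N+H/j$ is nef and big, so one of its multiples has a non-zero effective section. Taking powers and multiplying, we obtain non-zero effective sections $t_j$ of $m_j(\alpha+2H/j)$, for new integers $m_j$, such that $\liminf_j\operatorname{ord}_{\tilde x}(t_j)/m_j>0$.

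\medskip
\noindent\emph{\textbf{Step 2: The subvariety $Z$.}}
Since $\Qb$ is countable, only countably many divisorial valuations $w$ have a center on $V$. After extraction, the limit
\[\theta(w):=\lim_j w(t_j)/m_j\in[0,+\infty]\]
exists for all of them. Consider the centers which contain $x$ of the valuations with $\theta(w)>0$. There is at least one, by Step 1. Let $Z$ be a maximal one. Then $Z\neq V$. Write $z$ for its dimension and $p$ for its codimension.

The local ring of $V$ along $Z$ is normal and excellent, hence analytically irreducible. By Izumi's theorem \cite{Re,HS}, any two divisorial valuations centered at its maximal ideal are bounded by multiples of one another. Thus $\theta(w)>0$ for every $w$ with center $Z$.

Let $\rho:\tilde V\to V$ be a projective resolution on which the ideal of $Z$ becomes invertible. Let $E$ be the part of the corresponding divisor whose components dominate $Z$. There is a rational number $\varepsilon>0$ such that
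\begin{equation}\label{eq:order}
\operatorname{div}(t_j)\geq2\varepsilon m_jE\quad\text{for all large }j.
\end{equation}
We shall prove that $Z$ is dominated by $\alpha$, with constant $\varepsilon^{-p}$.

\medskip
\noindent\emph{\textbf{Step 3: A B\'ezout inequality.}}
By approximation, it suffices to treat nef models $N_0,\ldots,N_z$. Fix $\delta>0$ and $A$ as in \eqref{eq:models}. We may assume that $A$ and the $N_i$ are defined on a single projective compactification $\bar V$ of $V$. Extend $\rho$ to a morphism $X\to\bar V$, where $X$ is a smooth projective compactification of $\tilde V$. We still write $E$ and $Z$ for the closures.

Fix $\tau>0$, and let $G$ be given by Lemma~\ref{lm:jets}. For a rational $c\in(0,\varepsilon)$, put
\[A':=A+\tau\one+cG,\qquad\beta:=A'-\varepsilon E.\]
The bundle $A'$ is nef, and $\beta$ will only be used as a geometric class. Since $-E$ is nef on the fiber of $\rho$ over the generic point of $Z$, so is $\beta$.

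If $\gamma$ is a cycle class of dimension $z$ on the support of $E$, define $\deg_Z\gamma$ by $\rho_*\gamma=(\deg_Z\gamma)[Z]$. For a cycle $W$ of dimension $z+i$ on $X$, with $0\leq i\leq p$, set
\[a(W):=(A'^{\,i}\cdot N_0\cdots N_z|W),\qquad b(W):=\varepsilon\sum_{u=0}^{i-1}\deg_Z\big(A'^{\,u}\cdot\beta^{i-1-u}\cdot E\cdot W\big).\]
The number $b(W)$ depends only on the rational equivalence class of $W$. For $i\geq1$,
\begin{equation}\label{eq:rec}
b(W)=\varepsilon\deg_Z(A'^{\,i-1}\cdot E\cdot W)+b(\beta\cdot W).
\end{equation}
Put $h_Z:=(N_0\cdots N_z|Z)\geq0$.

\begin{claim}
For every effective cycle $W$, we have $a(W)\geq h_Z\,b(W)$.
\end{claim}

We argue by induction on $i$, and we may assume that $W$ is a subvariety. If $i=0$, or if $\rho(W)$ does not contain $Z$, then $b(W)=0$ and $a(W)\geq0$.

Assume that $\rho(W)=Z$. Then $W\subset E$. If $W_\eta$ is the generic fiber of $W\to Z$, we have
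\[b(W)=\deg\big((A'^{\,i}-\beta^i)\cdot W_\eta\big)\leq\deg(A'^{\,i}\cdot W_\eta),\]
and the inequality follows from (P3).

Assume finally that $\rho(W)$ strictly contains $Z$, so that $W\not\subset E$. By maximality of $Z$, the multiplicity $l$ of $t_j$ along $W$ is at most $cm_j$ for large $j$. Fix such a $j$, so large that \eqref{eq:order} holds and $t_j$ is an effective section of $m_jA$. Replacing $t_j$ by a power, we may assume that $m=m_j$ is as divisible as we wish.

Take the section given by Lemma~\ref{lm:jets}, and multiply it by an effective section of $(cm-l)G$ which does not vanish identically on $W$. We get a non-zero effective section $\sigma$ of $mA'|_W$. As $l\leq\varepsilon m$, \eqref{eq:order} shows that the derivatives of order $l$ of $t_j$ are divisible by the local equations of $\varepsilon mE$. Hence
\[\tfrac1m\operatorname{div}(\sigma)=\varepsilon\,E\cdot W+R,\]
where $R$ is an effective cycle in the class $\beta\cdot W$. By (P1),
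\[a(W)\geq\varepsilon\,a(E\cdot W)+a(R).\]
Applying (P3) to the components of $E\cdot W$ which dominate $Z$, and discarding the others, we find $a(E\cdot W)\geq h_Z\deg_Z(A'^{\,i-1}\cdot E\cdot W)$. By induction, $a(R)\geq h_Z\,b(\beta\cdot W)$. The Claim now follows from \eqref{eq:rec}.

\medskip
\noindent\emph{\textbf{Step 4: Conclusion.}}
Apply the Claim to $W=X$ and let $c\to0$. The bundle $A$ is trivial on the fibers of $\rho$, so $b(X)$ tends to $\varepsilon^p\deg_Z\big((-E)^{p-1}\cdot E\big)$. This degree is the multiplicity of $V$ along $Z$, which is at least $1$. Therefore
\[(A+\tau\one)^p\cdot N_0\cdots N_z\geq\varepsilon^p\,(N_0\cdots N_z|Z).\]
The number $\varepsilon$ was chosen before $\tau$, $\delta$ and the $N_i$. Letting $\tau\to0$ and $\delta\to0$ ends the proof.\qed

\section{Comparison of nef heights}\label{sec:comparison}

Let $L$ and $M$ be as in Theorem~\ref{tm:D}. Put
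\[\alpha:=L+M,\qquad r:=\nu(L)=\nu(\alpha),\qquad e:=n-r.\]
We may assume that $V$ is affine, with coordinates $x_1,\ldots,x_q$. Write $H_i=H_{x_i}$. The nef line bundle $H:=\sum_iH_i$ is geometrically big on every closed subvariety of $V$. In particular $\one\cdot L^r\cdot H^e>0$. Products with a repeated $H_i$ vanish. So, after renumbering,
\[\one\cdot L^r\cdot\Pi>0,\qquad\text{where }\ \Pi:=H_1\cdots H_e.\]
Put $H':=H_1+\cdots+H_e$. Then $L+H'$ is geometrically big, and every product containing $\Pi\cdot H'$ is zero. The product $\Pi$ plays the role of a polarization in the sense of Moriwaki \cite{Mo}.

\begin{proposition}\label{prop:comparison}
Assume that one of the following holds:
\[\mathrm{(a)}\ \ L+H'\text{ is big},\qquad\qquad\mathrm{(b)}\ \ \alpha^{r+1}\cdot\Pi=0.\]
Then there is $\lambda>0$ such that $h_L\geq\lambda h_M$ on a dense Zariski open set.
\end{proposition}

\begin{proof}
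Put $\kappa=0$ in case (a) and $\kappa=1$ in case (b). The line bundle $L+H'+\kappa\one$ is big. By (P2), there is an integer $C$ such that a multiple of
\[C(L+H'+\kappa\one)-M-H\]
has a non-zero effective section $\sigma$. Let $U=\{\sigma\neq0\}$, let $\lambda=1/(2C(n+1))$, and put
\[P:=L-\lambda M=\alpha-(1+\lambda)M.\]

\begin{claim}
If $Z$ is dominated by $\alpha$ and meets $U$, then $P|_Z$ is pseudo-effective.
\end{claim}

Let us first deduce the proposition. Take $x\in U(\Qb)$, and let $Z$ be minimal among the subvarieties through $x$ which are dominated by $\alpha$. If $h_P(x)<0$, the Claim and Proposition~\ref{prop:domination}, applied on $Z$, give a smaller one. Hence $h_P(x)\geq0$, as required.

We now prove the Claim. Let $z=\dim Z$ and $p=n-z$. Consider on $Z$ a product of $z+1$ factors taken from $L,M,\one,H_1,\ldots,H_e$. It vanishes if some $H_i$ is repeated. Suppose it contains only $b<e$ of the $H_i$. By domination, it is at most a multiple of a product on $V$ in which $\alpha+\one$ occurs
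\[p+z+1-b\geq r+2\]
times, and this is zero by Lemma~\ref{lm:vanishing}. Thus \emph{the product vanishes unless each of $H_1,\ldots,H_e$ occurs exactly once}.

Since $\sigma|_Z\neq0$, repeated use of (P1) gives
\[0<(\one\cdot H^z|Z)\leq C^z\,\big(\one\cdot(L+H')^z|Z\big).\]
In particular $z\geq e$. For a rational $\delta>0$, put $A_0:=L+\delta\one$ and $A:=A_0+\delta H'$. Then $(A^{z+1}|Z)>0$, and for $N\in\{L,M\}$,
\begin{equation}\label{eq:expand}
(A^z\cdot N|Z)=\frac{z!\,\delta^e}{(z-e)!}\,(A_0^{z-e}\cdot\Pi\cdot N|Z).
\end{equation}
We assert that
\begin{equation}\label{eq:key}
(A_0^{z-e}\cdot\Pi\cdot M|Z)\leq C\,(A_0^{z-e}\cdot\Pi\cdot L|Z).
\end{equation}
In case (a), this is (P1) for the section $\sigma$, because $\Pi\cdot H'=0$.

In case (b), domination shows that $(L^i\cdot M^j\cdot\Pi|Z)=0$ whenever $i+j=z-e+1$. If $z=e$, both sides of \eqref{eq:key} are zero. Otherwise, for $N\in\{L,M\}$,
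\[(A_0^{z-e}\cdot\Pi\cdot N|Z)=(z-e)\,\delta\,(\one\cdot L^{z-e-1}\cdot\Pi\cdot N|Z).\]
Now \eqref{eq:key} follows again from (P1), because $\Pi\cdot H'=0$ and $\one^2=0$.

By \eqref{eq:expand} and \eqref{eq:key},
\[(A^z\cdot M|Z)\leq C\,(A^z\cdot L|Z)\leq C\,(A^{z+1}|Z).\]
Our choice of $\lambda$ allows us to apply (P2) on $Z$. So a multiple of $A-\lambda M=P+\delta(H'+\one)$ has a non-zero effective section on $Z$, for every $\delta$. This proves the Claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:D}]
The pair $(L+\one,M)$ satisfies (a), which gives the first assertion.

Assume now that $\ess(\alpha)=0$. If we had $\alpha^{r+1}\cdot\Pi>0$, then $\alpha+H'$ would be big, and the pair $(\alpha,\one)$ would satisfy (a). This would give $h_\alpha\geq\lambda>0$ on a dense open set, a contradiction. So the pair $(L,M)$ satisfies (b), which gives the second assertion.
\end{proof}

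\section{Preperiodic points in fiber powers of a hypersurface}\label{sec:fiber}

\subsection{The adelic line bundles of a family}
Let $(f,\cY)$ be a family of marked hypersurfaces over $S$, and put $s=\dim S$. In this section we only prove statements of Zariski density, so we may replace $S$ by a dense open subset of a finite cover. We thus assume that $S$ is smooth and affine, and that $\cY=\sum n_i\cY_i$, where each $\cY_i$ is flat over $S$ with geometrically integral fibers.

By \cite[Theorem~6.1.1]{YZ}, there is a nef adelic line bundle $L_f$ on $\cX$ with $f^*L_f=dL_f$. Its height is the fiberwise canonical height and its curvature is $\hT_f$. Let $M_i$ be the Deligne pairing of $k$ copies of $L_f|_{\cY_i}$, and put $M=\sum n_iM_i$. These are nef adelic line bundles on $S$, whose formation commutes with base change \cite[Theorem~4.1.3]{YZ}. The curvature of $M$ is $T_{f,\cY}$, and
\[h_M(t)=k\deg(Y_t)\,\hh_{f_t}(Y_t),\]
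where $\deg(Y_t)$ does not depend on $t$. Let
\[m:=\nu(M).\]
By (P5), this is the largest integer with $T_{f,\cY}^{\,m}\neq0$. Hence $\mu_{f,\cY}\neq0$ if and only if $m=s$.

\begin{lemma}\label{lm:curve}
A curve in $S$ is stable if and only if $\hh_{f_t}(Y_t)$ is bounded on a dense open subset of it.
\end{lemma}

\begin{proof}
Restricting the family, we may assume that $S$ is this curve. Stability then means $\nu(M)=0$. In that case $h_M$ is bounded on a dense open set, by Theorem~\ref{tm:D} with $L=0$. Otherwise $M+\one$ is big, and by (P2) $h_M$ is unbounded on every dense open set.
\end{proof}

\subsection{A fiber power of maximal rank}
Fix a nef and geometrically big $H$ on $S$. Expanding $M^m$, we find indices $i_1,\ldots,i_m$, possibly with repetitions, such that
\begin{equation}\label{eq:indices}
\one\cdot M_{i_1}\cdots M_{i_m}\cdot H^{s-m}>0.
\end{equation}
Let $\cX^{[m]}$ be the $m$-th fiber power of $\cX$, with the diagonal action $f^{[m]}$, and put
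\[V:=\cY_{i_1}\times_S\cdots\times_S\cY_{i_m}\subset\cX^{[m]}.\]
This is a variety of dimension $n=s+(k-1)m$. Let $L_j$ be the pull-back of $L_f$ by the $j$-th projection, and put $L:=L_1+\cdots+L_m$. We also write $M$ and $H$ for their pull-backs to $V$. If $m=0$, then $V=S$ and $L=0$.

\begin{lemma}\label{lm:rank}
On $V$, we have $\nu(L)=\nu(L+M)=km$.
\end{lemma}

\begin{proof}
Consider a geometric intersection number
\[I=\one\cdot L_1^{a_1}\cdots L_m^{a_m}\cdot M^b\cdot H^c,\qquad\textstyle\sum_j a_j+b+c=n.\]
If some $a_j$ exceeds $k$, then $I=0$ by (P5), since $\hT_f^{\,k+1}=0$, see \cite[\S1.2]{GTV}. If some $a_j$ is less than $k-1$, then more than $n-(k-1)$ of the other factors come from the fiber product with the $j$-th factor removed. That variety has dimension $n-(k-1)$, so again $I=0$.

In the remaining case, let $J=\{j:a_j=k\}$. The projection formula for Deligne pairings \cite[Lemma~4.6.1]{YZ}, applied to each factor in turn, shows that $I$ is a positive multiple of
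\[\Big(\one\cdot\prod_{j\in J}M_{i_j}\cdot M^b\cdot H^c\,\Big|\,S\Big).\]
Taking $J=\varnothing$ and $b=0$, we see that $L+H$ is geometrically big. It can thus be used to compute numerical dimensions on $V$. Taking $J=\{1,\ldots,m\}$ and $b=0$, we get $\nu(L)\geq km$ from \eqref{eq:indices}. Finally, if $\sum_j a_j+b>km$, then $\#J+b>m=\nu(M)$, and $I=0$. Hence $\nu(L+M)\leq km$.
\end{proof}

The integer $km$ is also the relative dimension of $\cX^{[m]}$. This coincidence is the place where codimension one is used. It allows us to apply the following result.

\begin{theorem}[DeMarco--Mavraki \cite{DM2}]\label{tm:DM}
Let $g$ be a complex algebraic family of polarized endomorphisms of relative dimension $N$, and let $V$ be a subvariety of the total space, flat over the base. If $\hT_g^{\,N}\wedge[V]\neq0$, then the preperiodic points of $g$ are Zariski dense in $V$.
\end{theorem}

This is a special case of the implication $(2)\Rightarrow(1)$ of the main conjecture of \cite{DM2}, which is proved there. It is stated for endomorphisms of projective space. One reduces to that case by Fakhruddin's equivariant embedding \cite{Fak}, after which the relative special dimension of $V$ is at most $N$.

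\subsection{Subvarieties of bounded height}

\begin{theorem}\label{tm:dense}
There are a constant $C$ and locally closed subvarieties $S_j\subset S$, of dimension at least $s-m$ and with Zariski dense union, such that
\[\hh_{f_t}(Y_t)\leq C\quad\text{for all }j\text{ and all }t\in S_j(\Qb).\]
If $\ess(M)=0$, one can take $C=0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lm:rank} and Theorem~\ref{tm:D}, there is a dense open set $U\subset V$ on which $h_M\leq C(h_L+1)$.

Assume that $\ess(M)=0$. We check that $\ess(L+M)=0$ on $V$. A dense open subset of $V$ meets the fiber $V_t$ for all $t$ in a dense open subset of $S$. Among these parameters, choose $t$ with $h_M(t)$ small. Each $Y_{i,t}$ then has small height. By (P6), points of small canonical height are Zariski dense in $Y_{i,t}$, hence in the product $V_t$. This proves the assertion. So, in this case, we may choose $U$ such that $h_M\leq Ch_L$ on $U$.

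For $u>u'\geq0$, let $V_{u,u'}\subset V$ be the locus where the iterates of $f^{[m]}$ of orders $u$ and $u'$ coincide. It is defined over $\Qb$, and it is finite over $S$ because the maps are polarized. It is the preimage of the diagonal of $\cX^{[m]}\times_S\cX^{[m]}$. As $\pi$ is smooth, it is locally cut out in $V$ by $km$ equations. Its irreducible components therefore have dimension at least
\[n-km=s-m.\]
By Lemma~\ref{lm:rank} and (P5), we have $\hT_{f^{[m]}}^{\,km}\wedge[V]\neq0$. By Theorem~\ref{tm:DM}, the union of all these components is Zariski dense in $V$. (This is obvious when $m=0$.) The same is then true of the union of the components $Z_j$ which meet $U$.

The height $h_L$ vanishes on $Z_j$. Hence $h_M\leq C$ on $Z_j\cap U$, and $h_M=0$ there if $\ess(M)=0$. It remains to take for $S_j$ a dense open subset of the image of $Z_j$ which is contained in the image of $Z_j\cap U$.
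\end{proof}

\section{Height gaps and uniformity: proof of the main results}\label{sec:proofs}

\subsection{General families of hypersurfaces}

\begin{proof}[Proof of Theorem~\ref{tm:A}]
The hypothesis says that $\ess(M)=0$. The conclusion is the last assertion of Theorem~\ref{tm:dense}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:B}]
(1) Suppose that $\mu_{f,\cY}=0$. Then $m<s$, so the subvarieties $S_j$ of Theorem~\ref{tm:dense} have positive dimension. They are covered by curves, which are stable by Lemma~\ref{lm:curve}. So stable curves are Zariski dense.

Conversely, if $\mu_{f,\cY}\neq0$, then $M+\one$ is big. By (P2), $h\leq C(h_M+1)$ on a dense open set. By Lemma~\ref{lm:curve}, no stable curve meets this set.

(2) Let $S'\subset S$ be a closed subvariety which is not contained in $\mathscr{E}$. By Noetherian induction, it is enough to prove the inequality on a dense open subset of $S'$. If $S'$ is a point, this is clear. Otherwise, apply Section~\ref{sec:fiber} to the restriction of the family to $S'$.

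Stable curves are not Zariski dense in $S'$, so $M$ is geometrically big by (1). Parameters of height zero are not Zariski dense either, so $\ess(M)>0$ by Theorem~\ref{tm:A}. By (P6), $M$ is big. Then (P2) gives $h+1\leq Ch_M$ on a dense open subset of $S'$.

For the last assertion, note that the inequality fails at every parameter of height zero. By Lemma~\ref{lm:curve}, it also fails at infinitely many points of each stable curve.
\end{proof}

Every subvariety of $\mathscr{M}_d^k$ is dominated, by a generically finite map, by the base of a family of endomorphisms. The induction above therefore applies directly to the critical height on $\mathscr{M}_d^k$, with exceptional set $\mathscr{E}_d^k$.

\subsection{The critical height}
We use two facts from \cite{GTV}, valid for all $k,d\geq2$.
\begin{itemize}
\item There is a family of endomorphisms of $\Pb^k$ whose base $S$ maps dominantly and generically finitely to $\mathscr{M}_d^k$, and whose critical hypersurfaces are irreducible \cite[Lemma~2.1 and \S7.1]{GTV}.
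\item Some regular polynomial endomorphism $g_0$ has a neighborhood $\Omega$ in $\mathrm{End}_d^k(\C)$ whose image in $\mathscr{M}_d^k(\C)$ lies in the support of the bifurcation measure \cite[Theorem~4.1 and proof of Theorem~C]{GTV}.
\end{itemize}
We take $S$ smooth and affine, $\cX=\Pb^k\times S$, and $\cY$ the critical divisor. The second fact shows that $M$ is geometrically big.

\begin{lemma}\label{lm:big}
The line bundle $M$ is big.
\end{lemma}

\begin{proof}
We first construct a trapping region. Let $O\subset\Pb^k(\C)$ be the complement of a large closed ball of $\C^k$. Then $g_0(\overline O)\subset O$, and the equilibrium measure $\mu_{g_0}$ gives no mass to $\overline O$. Since the hyperplane at infinity is critical for $g_0$, the measure $T_{g_0}^{k-1}\wedge[\Crit(g_0)]$ charges $O$.

Both measures depend continuously on the map. After shrinking $\Omega$, there is thus a compact set $K\subset O$ such that every $g\in\Omega$ satisfies
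\[g(O)\subset K,\qquad\big(T_g^{k-1}\wedge[\Crit(g)]\big)(O)>0,\qquad\mu_g(O)<1.\]
As $\mu_g$ is ergodic and $O$ is forward invariant, in fact $\mu_g(O)=0$.

Choose a non-empty open set $W\subset S(\C)$ over which $f_t$ is conjugate to a map of $\Omega$, by an automorphism depending continuously on $t$. We may assume $W\subset\operatorname{supp}\mu_{f,\cY}$, and we use the conjugated coordinates over $W$. Let $\chi(x,t)=\chi_1(x)\chi_2(t)$, where $\chi_1,\chi_2\geq0$ are continuous with compact supports in $O$ and $W$, with $\chi_1=1$ on $K$ and $\chi_2\neq0$.

Assume now that $M$ is not big. By (P6), $\ess(M)=0$. The nef line bundle $L_f+M$ is geometrically big on both $\cY$ and $\cX$. Its essential minimum is zero on both, as in the proof of Theorem~\ref{tm:dense}. By the equidistribution theorem \cite[Theorem~5.4.3]{YZ}, the Galois orbits of any generic sequence whose height tends to zero converge to the normalized top power of the curvature. Call these probability measures $\mu_\cY$ and $\mu_\cX$. For positive constants $c$ and $c'$,
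\[\mu_\cX=c\int\mu_{f_t}\,d\mu_{f,\cY}(t),\qquad\mu_\cY\geq c'\int T_{f_t}^{k-1}\wedge[Y_t]\,d\mu_{f,\cY}(t).\]
Hence $\int\chi\,d\mu_\cX=0$. On the other hand, since $g^u(O)\subset K$ for all $u\geq1$, there is $c_0>0$ such that
\[\int\chi\circ f^u\,d\mu_\cY\geq2c_0\quad\text{for all }u\geq1.\]

The irreducible hypersurfaces $f^u(\cY)$ are pairwise distinct, since otherwise $h_M$ would vanish identically. Enumerate the proper closed subvarieties of $\cX$, and fix a generic sequence $(y_j)$ in $\cY$ whose height tends to zero. For each $l\geq1$, choose $u\geq1$ such that $f^u(\cY)$ lies in none of the first $l$ subvarieties. Then choose $j$ so large that $x_l:=f^u(y_j)$ avoids them, has height at most $1/l$, and has a Galois orbit on which the mean of $\chi$ is at least $c_0$.

The sequence $(x_l)$ is generic in $\cX$, and its height tends to zero. Its equidistribution gives $\int\chi\,d\mu_\cX\geq c_0$, a contradiction.
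\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:C}]
The inequality outside $\mathscr{E}_d^k$ is Theorem~\ref{tm:B}. By Lemma~\ref{lm:big} and (P2), such an inequality holds on a dense open set. The last assertion of Theorem~\ref{tm:B} then gives $\mathscr{E}_d^k\neq\mathscr{M}_d^k$.

For the uniform bound we follow \cite{DGH,GGK}. Let $L=L_1+\cdots+L_{s+1}$ on the fiber power $\cY^{[s+1]}$, which has dimension $k(s+1)-1$. By the projection formula for Deligne pairings,
\[L^{k(s+1)}\geq L_1^k\cdots L_{s+1}^k=M^{s+1}>0.\]
By (P2), after decreasing $\varepsilon$, there is a proper closed subset $Z\subset\cY^{[s+1]}$ outside which
\[\sum_{j=1}^{s+1}\hh_{f_t}(x_j)>(s+1)\,\varepsilon\,\big(h([f_t])+1\big).\]
For $t$ in a dense open subset of $S$, the fiber $Z_t$ is a proper closed subset of $Y_t^{s+1}$, of bounded degree. Let $\Sigma_t\subset Y_t$ be the set in the statement. Then $\Sigma_t^{s+1}\subset Z_t$.

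By \cite[Lemma~4.3]{GGK}, this inclusion forces $\Sigma_t$ into a proper closed subset of $Y_t$, whose degree is bounded in terms of $s$, $k$ and the degrees of $Y_t$ and $Z_t$. The conclusion is invariant under conjugacy, and the image of a dense open subset of $S$ contains a dense open subset of $\mathscr{M}_d^k$. This ends the proof.
\end{proof}

\end{document}
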